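\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\Lag}{\mathcal L}
\newcommand{\Emb}{\operatorname{Emb}}

\title{Spaces of Lagrangian tori and spaces of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every knot in a symplectic 4--manifold is surrounded by thin Lagrangian tori. We show that in the product of a surface with $\C$ this construction accounts for all the topology of the space of Lagrangian tori that are nontrivial on fundamental groups: that space is weakly homotopy equivalent to the space of non-contractible smooth knots. In $\R^4$ we show that the homology of the space of knots injects, in degrees at least 5, into the homology of the space of Lagrangian tori. As a consequence, the Hamiltonian orbit of a non-monotone product torus in $\R^4$ has exponentially growing Betti numbers.
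\end{abstract}

\section{Introduction}

\subsection{Circles in a surface}

The closed connected Lagrangians in a symplectic surface are its embedded circles. The contractible ones are described by a classical fact.

\begin{theorem}
Let $S$ be a connected oriented surface other than the sphere. The space of contractible embedded circles in $S$ is weakly homotopy equivalent to $S$.
\end{theorem}

\begin{proof}[Sketch proof]
Such a circle bounds a unique disc. Choose a point in the disc, which is a contractible choice. The Riemann map centered at this point shrinks the circle onto it.
\end{proof}

We carry out a version of this argument for Lagrangian tori in dimension 4. The disc becomes a solid torus foliated by holomorphic discs, and its center becomes a knot. A single knot in a 4--manifold is determined by its homotopy class, but families of knots have a great deal of topology. We will see that Lagrangian tori inherit it.

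\subsection{Tubes: a four dimensional analog of small circles}

Let $\Lag(M)$ be the space of embedded Lagrangian tori in a symplectic 4--manifold $M$, and let $\K(M)$ be the space of smoothly embedded circles. Both are unparametrized. A circle is isotropic, so it has a neighborhood modelled on $\C\times T^*S^1$. The product of a small circle in $\C$ with the zero section is a Lagrangian torus there. This well known construction (see for example \cite{Ch,Mo}) defines the \emph{tube map}
\[ \tau\colon \K(M)\to\Lag(M). \]
Call a knot or a torus \emph{essential} if its fundamental group has nontrivial image in $\pi_1(M)$.

\begin{theorem}\label{A}
Let $\Sigma$ be a compact connected symplectic surface, possibly with boundary, which is not simply connected. Let $M=\operatorname{int}\Sigma\times\C$ with the product form. Then $\tau$ is a weak homotopy equivalence from the space of essential knots in $M$ to the space of essential Lagrangian tori in $M$.
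\end{theorem}

\begin{corollary}\label{corA}
Essential Lagrangian tori in $M$ are classified up to Lagrangian isotopy by the nontrivial conjugacy classes of $\pi_1(\Sigma)$, taken up to inversion. If $\Sigma$ is an annulus, the component of the product tori has a fundamental group which is not finitely generated.
\end{corollary}

For $M=\R^4$ we write simply $\K$ and $\Lag$. Let $\K^+$ be the space of oriented knots. Let $\Lag^+$ be the space of Lagrangian tori equipped with a generator of the kernel of the Maslov class.

\begin{theorem}\label{B}
For $n\ge5$ and any coefficient group, the tube map induces injections $H_n(\K)\to H_n(\Lag)$ and $H_n(\K^+)\to H_n(\Lag^+)$.
\end{theorem}

Write $T(a,b)\subset\C^2$ for the product of circles enclosing areas $a$ and $b$. We say that Betti numbers \emph{grow exponentially} if the Poincar\'e series has radius of convergence less than one.

\begin{corollary}\label{corB}
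If $a\ne b$, the rational Betti numbers of the Hamiltonian orbit of $T(a,b)$ grow exponentially. So do the mod 2 Betti numbers of $\Lag$ and of the Hamiltonian orbit of the Chekanov torus.
\end{corollary}

The compactly supported symplectomorphism group of $\R^4$ is contractible \cite{Gr}. So each of these orbits is also a classifying space for the stabilizer of the torus.

The earlier computations of spaces of Lagrangians known to us have finite dimensional answers. Eliashberg and Polterovich proved that Lagrangian planes in $\R^4$ which are flat at infinity form a contractible space \cite{EP1}. Coffey identified the spaces of standard Lagrangian embeddings $\R P^2\to\C P^2$ and $S^2\to S^2\times S^2$ with compact Lie groups \cite{Co}. Hind, Pinsonnault and Wu treated spheres in $T^*S^2$ \cite{HPW}. For tori, Dimitroglou Rizell, Goodman and Ivrii proved that $\Lag$ is connected \cite{DGI}, and Yau computed the monodromy action of $\pi_1(\Lag)$ on the homology of the torus \cite{Ya}. Recent work concerns nearby pinwheels \cite{ABH} and Klein bottles \cite{GWY}.

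We take from \cite{DGI} the plan of filling a torus by holomorphic planes, straightening their ends, and using inflation to correct the characteristic flow of the filling. Correcting that flow is an idea which goes back to \cite{EP1}. To work with any number of parameters we must allow non-generic almost complex structures. We control them by self-intersection numbers in place of Fredholm indices. In $\R^4$ a torus may also have two different fillings. We show that their cores then bound canonical discs, so that the ambiguity affects only a Grassmannian.

We do not determine the full homotopy type of $\Lag$. The tube map is not an equivalence in this case, because $\pi_1(\K)=\Z/2$ while Yau's monodromy group is infinite. It remains open whether Theorem \ref{B} accounts for all the homology in high degrees.

\section{Definitions and applications}

\subsection{Conventions}

Spaces of submanifolds have the $C^\infty$ topology. A \emph{family} is a continuous family over a finite polyhedron. We call a choice \emph{contractible} if it can be made in any family, extending a given choice over a subpolyhedron, possibly after shrinking neighborhoods. A construction that depends only on contractible choices induces maps on homotopy and homology groups. The map $\tau$ is understood in this sense. We use Moser's lemma and the symplectic neighborhood theorems with parameters.

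\subsection{Tubes}

\begin{definition}
A \emph{ruled solid torus} is an embedded solid torus $V\subset M$ with Lagrangian boundary, fibered over a circle by symplectic discs. A \emph{core} of $V$ is a section of this fibration in the interior of $V$. It is a contractible choice. A \emph{tube} is a ruled solid torus with a circle action which preserves $\omega|_V$ and is conjugate on each disc to the standard rotation.
\end{definition}

Let $K$ be a knot. Choose a complement $\Pi$ to $TK$ in $(TK)^\omega$, a compatible Hermitian structure on $\Pi$, and a unitary connection. The total space of $\Pi\oplus T^*K$ has a symplectic form, given in parallel trivializations by $\omega_\C+dt\wedge ds$. Here $u\in\C$ is the coordinate in $\Pi$, and $(s,t)$ are coordinates on $T^*K$. A neighborhood of $K$ in this model embeds symplectically in $M$, with differential the identity on $\Pi\oplus TK$. For small $a$ we call
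\[ \{\pi|u|^2\le a,\ t=0\} \]
a \emph{standard tube}, and we define $\tau(K)$ to be its boundary. All the choices are contractible.

\begin{lemma}\label{shrink}
The boundaries of a family of tubes are homotopic in $\Lag(M)$ to the image under $\tau$ of their cores.
\end{lemma}

\begin{proof}
Take the fixed circle $K$ as core, and let $\Pi$ be the bundle of tangent planes to the discs along $K$. Identify $V$ with a disc bundle in $\Pi$, equivariantly and preserving area on each disc. After choosing a connection we have $\omega|_V=\omega_\C+dh\wedge ds$, where $h=h(|u|^2,s)$ vanishes on $K$. This is also the form induced on the graph $\{t=h\}$ in the model. By the coisotropic neighborhood theorem, the identification of $V$ with this graph extends to neighborhoods.

The tori $\{\pi|u|^2=a',\ t=\lambda h\}$ are all Lagrangian. First decrease $a'$ with $\lambda=1$. Once $a'$ is small, decrease $\lambda$ to $0$.
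\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{corA}]
Homotopic knots in a 4--manifold are isotopic, which gives the first statement. Budney and Gabai show that the fundamental group of the component of $S^1\times pt$ in $\Emb(S^1,S^1\times S^3)$ is abelian of infinite rank \cite{BG}. A generic loop of knots misses a fixed circle. So the corresponding group for $S^1\times\R^3$ surjects onto this one. Forgetting the parametrization divides only by a cyclic subgroup.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
The rational Betti numbers of the space $\K_{\rm long}$ of long knots in $\R^4$ grow exponentially \cite{LTV,Tu}. This property passes in turn to the following spaces:
\begin{enumerate}
\item $\Emb(S^1,S^4)\simeq SO(5)\times_{SO(3)}\K_{\rm long}$ (see \cite{Bu});
\item the space of such embeddings together with a point in the complement, which fibers over $\Emb(S^1,S^4)$ with fiber homotopy equivalent to $S^2$;
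\item $\Emb(S^1,\R^4)$, which is the fiber of the previous space over $S^4$;
\item $\K^+$, over which $\Emb(S^1,\R^4)$ is a circle bundle up to homotopy.
\end{enumerate}
The mod 2 Betti numbers of a double cover are at most twice those of the base. By Theorem \ref{B}, it therefore suffices to homotope the image under $\tau$ of any family of oriented knots into the given orbit.

For $\delta\ge0$ consider the tori
\[ \{\pi(|z_2|^2-|z_1|^2)=\delta,\ z_1z_2\in\gamma\}, \]
where $\gamma$ is a small circle about $1$ enclosing reduced area $a$. They bound tubes about a knot $K_\delta$ of action $\delta$. For $\delta=0$ they are Chekanov tori \cite{Ch,EP2}. For $\delta>0$, moving $\gamma$ to a circle about $0$ through curves of the same reduced area gives a Hamiltonian isotopy to $T(a,a+\delta)$.

Fix any $a>0$ and $\delta\ge0$. Enlarge the given family so that it is connected and contains $K_0$. Use connections with trivial holonomy whose parallel longitudes have Maslov index zero. The periods of a standard tube are then the area of its discs and the action of its core.

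We now adjust the action. Replacing a knot by the graph of a $C^0$--small section $u$ of $\Pi$ changes its action by the signed area enclosed by $u$. For $u=\sum_j\epsilon_je^{2\pi iN_js}$ with distinct integers $N_j$, this area is $\pi\sum_j N_j\epsilon_j^2$. Cover the parameter space by finitely many open sets over which $s$ and a parallel frame can be chosen. Assign to each set one large positive and one large negative frequency. Using a partition of unity to choose the $\epsilon_j^2$, we make every action equal to $\epsilon\delta$. This can be done continuously in small $\epsilon\geq0$, and so that $K_0$ is replaced by $K_{\epsilon\delta}$.

For small $\epsilon>0$, take standard tubes of area $\epsilon a$ about these knots and dilate by $\epsilon^{-1/2}$. The result is a connected family of Lagrangian tori with constant periods. It contains a member of the given orbit, so it lies in that orbit.
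\end{proof}

\section{$J$--holomorphic curves in the complement of a torus}

\subsection{Setup}

Given a family of tori, we compactify a large region containing it. In Theorem \ref{A} we use $X=\Sigma\times S^2$ and $Z=\Sigma\times\{\infty\}$. In Theorem \ref{B} we use $X=\C P^2$, and $Z$ is the line at infinity.

Choose a flat metric on $L$ and a Weinstein neighborhood, with orthonormal flat coordinates $(q,p)$. A tame almost complex structure $J$ on $X\setminus L$ is \emph{adapted} if it is standard near $Z\cup\partial X$ and satisfies
\[ J\partial_{p_i}=|p|^{-1}\partial_{q_i} \]
near $L$. These data form a contractible choice. Then $X\setminus L$ has a negative cylindrical end, whose closed Reeb orbits are the oriented closed geodesics of $L$. We stretch the neck by the tame structures $J^k$ on $X$ obtained by replacing $|p|$ with $f(k|p|)/k$. Here $f$ is positive, constant near $0$, and $f(r)=r$ for $r\ge1$.

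A \emph{curve} will mean a simple connected punctured $J$--holomorphic sphere of finite energy in $X\setminus L$. We regard it also as a surface with boundary on $L$. It is \emph{affine} if it misses $Z$. Let $n(A)$ be the sum of the covering multiplicities of the ends of $A$. Let $c(A)$ be its first Chern number relative to the trivialization near $L$ given by $TL\otimes\C$. For a plane, $2c(A)$ is the Maslov index. A curve with $e$ ends has Fredholm index
\begin{equation}\label{index}
e-2+2c(A),
\end{equation}
and prescribing the geodesic at one end lowers this by one \cite[Section 3]{DGI}.

The compactness theorem \cite{BEHWZ} applies to curves of bounded area and bounded topology, and to $J^k$--spheres as $k\to\infty$. We record the top level of a limit building as a \emph{limit cycle} $\sum m_BB$ of curves. Area and $c$ are preserved in the limit. The components of the building form a tree. Since $T^*L$ has no contractible Reeb orbits, every plane in the building lies in the top level.

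\subsection{Intersection numbers}

Define $A\cdot B$ by sliding the ends of $B$ to nearby parallel geodesics, different from those of $A$, and counting intersections with signs. This includes the case $A=B$. The number is constant in continuous families.

\begin{definition}
A \emph{leaf} is a plane $P$ with $n(P)=1$, $c(P)=1$ and $P\cdot P=0$.
\end{definition}

\begin{proposition}\label{int}
\begin{enumerate}
\item If $A\ne B$ then $A\cdot B\ge0$. If $A\cdot B=0$, the curves are disjoint and have no oriented asymptotic geodesic in common.
\item $A\cdot A\ge c(A)+n(A)-2$.
\item Every leaf is embedded and regular. The nearby leaves are parametrized by their asymptotic geodesics, and they foliate a smooth hypersurface.
\end{enumerate}
\end{proposition}

These are special cases of the intersection theory of punctured curves \cite{Hu,Si}, in the Morse--Bott form of \cite[Section 4]{We}, and of automatic transversality \cite{We}; see also \cite[Section 5]{DGI}. We recall why the formulas take this form.

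Let $\rho=\log|p|$ and let $l$ be arc length along a geodesic. Let $\theta$ be the angle of $p$, and $y$ the normal displacement in $L$. The linearized equation along the orbit cylinder is
\[ \theta_\rho-y_l+\theta=0,\qquad y_\rho+\theta_l=0. \]
Its modes of winding number zero are $(\theta,y)=(0,1)$ and $(e^{-\rho},0)$. Neither decays as $\rho\to-\infty$, so all decaying modes have winding number at least one. Hence two ends at the same geodesic link positively, and an end of multiplicity $m$ has writhe at least $m-1$. This gives (1). It also gives (2), by the relative adjunction formula
\[ A\cdot A=c(A)+e-2+2\delta(A)+\text{writhe}, \]
in which $\delta(A)\ge0$ vanishes exactly when $A$ is embedded.

We will often use the following consequence of (2). Affine curves always have ends, so
\begin{equation}\label{key}
\text{an affine curve with $c(A)\ge1$ and $A\cdot A\le0$ is a leaf.}
\end{equation}

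Given a primitive class $\alpha\in H_1(L)$, let $s$ be the circle valued coordinate whose level sets in $L$ are the geodesics in class $\alpha$. Let $t$ be the component of $p$ orthogonal to $\alpha$. Near $L$, the level sets of $(s,t)$ are holomorphic cylinders for $J$ and for every $J^k$.

\begin{lemma}\label{limit}
\begin{enumerate}
\item Suppose that $J$--curves $A_j$ have limit cycle $F$. For every curve $A$ we have $A\cdot A_j\ge A\cdot F$ for large $j$.
\item Let $A_j$ be $J_j^{k_j}$--spheres, where $k_j\to\infty$ and the adapted data $(L_j,J_j)$ converge to $(L,J)$. Suppose that all ends of the limit cycle are multiples of $\pm\alpha$. Then for small $r$ and large $j$, the map $(s,t)$ sends each component of $A_j\cap\{|p|\le r\}$ arbitrarily close to a point $(s_i,0)$, where $s_i$ is the position of an end of the cycle. The intersection number of two such limit cycles equals that of the corresponding classes in $X$.
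\end{enumerate}
\end{lemma}

\begin{proof}
(1) Deform $A$ so that in $\{|p|\le r\}$ it consists of covers of orbit cylinders, over geodesics used neither by $F$ nor by any $A_j$. For small $r$ these cylinders miss $F$. For large $j$, the intersections with $A_j$ outside $\{|p|\le r\}$ therefore add up to $A\cdot F$. The intersections inside are positive, as both surfaces are holomorphic there.

(2) Let $E$ be a component. The map $(s,t)$ sends $\partial E$ into small disjoint discs about the points $(s_i,0)$. Its degree is constant on the connected complement of these discs, and it is zero there because $t$ is bounded on $E$. By positivity of intersections with the level sets of $(s,t)$, the image of $E$ lies in the discs. It is connected, so it lies in one of them.

Given two such sequences, translate one of them slightly in the $s$ direction near $L$. Their parts in $\{|p|\le r\}$ become disjoint. The remaining intersections compute the intersection number of the limit cycles.
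\end{proof}

\begin{lemma}\label{break}
Let $S\subset X\setminus L$ be a $J$--sphere in the class of a line, or of a fiber $pt\times S^2$. There is a sequence of $J$--spheres, homologous to $S$ in $X\setminus L$, whose limit cycle has ends.
\end{lemma}

\begin{proof}
These spheres are embedded and have the least possible area. By automatic transversality, the evaluation map on the component of $S$ in their moduli space is open. If this component were compact, its image would be compact and open in the connected non-compact space $X\setminus L$. So it is not compact. Sphere bubbles are excluded by area.
\end{proof}

\subsection{Fillings}

\begin{definition}
A \emph{filling} of $(L,J)$ is a compact component of the space of affine leaves. Its \emph{class} is the class in $H_1(L)$ of the boundaries of its leaves.
\end{definition}

Proposition \ref{int} gives the following properties.
\begin{itemize}
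\item A filling has exactly one leaf for each geodesic in its class. The union of its leaves is a smoothly embedded open solid torus. In particular it has a core.
\item A filling continues uniquely to nearby $(L,J)$.
\item If the leaves of two fillings have intersection number zero, then either the fillings coincide, or they are disjoint and have different classes.
\end{itemize}

Leaves in a compact set converge to their orbit cylinders exponentially and uniformly, together with their derivatives in $s$. We can therefore cut off the difference, far down the end. This turns a compact family of disjoint leaves into disjoint embedded symplectic discs, which agree near $L$ with halves of the cylinders $\{s=\text{const},\,t=0\}$. We call this \emph{straightening}; compare \cite[Section 5]{DGI}. A straightened filling is a ruled solid torus with boundary $L$. Near its boundary, rotation along $\alpha$ is a circle action preserving $\omega$.

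\section{Essential tori: proof of Theorem \ref{A}}

Let $L_x$, $x\in Y$, be a family of essential tori, with adapted structures $J_x$. We use the following standard fact \cite{Gr,Mc}. For any tame almost complex structure on $X=\Sigma\times S^2$ which is standard near $Z\cup\partial X$, the spheres in the fiber class form a smooth fibration of $X$, and each meets $Z$ once. It holds because $\Sigma$ is aspherical, so that the fiber class cannot bubble.

A \emph{limit fiber} over $x$ is a limit cycle of $J_{x_j}^{k_j}$--fibers, where $x_j\to x$ and $k_j\to\infty$. By a diagonal argument, limits of limit fibers are limit fibers.

\subsection{The main geometric lemma}

\begin{proposition}\label{fibers}
The kernel of $\pi_1(L_x)\to\pi_1(\Sigma)$ is generated by a primitive class $\alpha$ of positive area and Maslov index 2. Moreover:
\begin{enumerate}
\item Every limit fiber has the form $N+P_1+\dots+P_m$, where $N$ meets $Z$ once and the $P_i$ are affine leaves in class $\alpha$. The curve $N$ has at most $m$ ends, and $c(N)=2-m$.
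\item Any two components of limit fibers over $x$ have intersection number zero.
\item For every geodesic $s$ in class $\alpha$, some limit fiber contains a leaf $P_s$ in class $\alpha$ ending on $s$. In any such limit fiber, $N$ has an end on $s$ with the opposite orientation. The curve $N=N_s$ and the number $m$ are determined by $(x,s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The image of $\pi_1(L_x)$ is a nontrivial abelian subgroup of $\pi_1(\Sigma)$. It has rank one: otherwise $\Sigma$ would be a torus, $L_x\to\Sigma$ would have nonzero degree, and $L_x$ would have nonzero area. So the kernel is $\Z\alpha$ with $\alpha$ primitive. Let $a$ and $\mu$ be the area and Maslov index of a disc in $X\setminus Z$ bounding $\alpha$.

Every end in a limit fiber is contractible in $X$, so it is a multiple of $\alpha$. Exactly one component $N$ meets $Z$, and it has multiplicity one. If the boundary of an affine component $A$ has total class $j\alpha$, then $A$ has area $ja$ and $c(A)=j\mu/2$, because $\pi_2(X\setminus Z)=0$. Choose the sign of $\alpha$ so that $a\ge0$. Then $j\ge1$ for every affine component. Let $m\alpha$ be the total boundary class of the affine components. Each end of $N$ leads to a subtree of the building which contains an affine plane. So $N$ has $e\le m$ ends, and $c(N)=2-m\mu/2$.

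To find $\mu$, temporarily take a generic adapted $J$, and a limit of fibers through a point of $L_x$. Then $m\ge1$ and $a>0$. Formula \eqref{index} for an affine plane gives $\mu>0$. For $N$ it gives $e+2-m\mu\ge0$, so $\mu\le3$. Since $\mu$ is even, $\mu=2$.

Return to the given $J_x$. We have $c(N)=2-m$ and $n(N)\ge m$, so $N\cdot N\ge0$ by Proposition \ref{int}. Affine components have $c\ge1$, so they too have nonnegative self-intersection. By Lemma \ref{limit}(2), $F\cdot F'=0$ for any two limit fibers over $x$, equal or not. Every term in the expansion of $F\cdot F'$ is nonnegative, so every term vanishes. This proves (2), and \eqref{key} gives (1).

For (3), take fibers through a point of $s$. By Lemma \ref{limit}(2), the part of the building near $L_x$ that contains this point has all its ends on $s$. Their classes add up to zero. At most one of these ends belongs to $N$, because the building is a tree. Hence one belongs to a leaf $P_s$, and one of the opposite orientation belongs to $N$. The same argument applies to any limit fiber containing such a leaf. By (2) and Proposition \ref{int}(1), two different curves $N$ cannot share this geodesic. Finally, $N$ determines $m$.
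\end{proof}

\subsection{The core of a Lagrangian torus}

Affine leaves in class $\alpha$ form a compact space over $Y$. Indeed, the components of a limit cycle are affine, with areas in $a\Z$. So there is just one, and it is a plane. The lower levels are then cylinders whose two ends have the same length, so they are trivial. Thus each such leaf belongs to a filling, and these fillings form a finite covering of $Y$.

By Proposition \ref{fibers}(2), the leaves $P_s$ all belong to one filling $V_x$. Since limits of limit fibers are limit fibers, $V_x$ depends continuously on $x$. Let $\kappa(L_x)$ be its core. This knot is essential, and it depends only on contractible choices.

\begin{lemma}\label{left}
The composition $\kappa\circ\tau$ is homotopic to the identity on every family.
\end{lemma}

\begin{proof}
Give the boundary of a standard tube a flat metric in which the circle orbits are orthogonal to the parallel direction. Use the Weinstein neighborhood in which the momenta are $\pi|u|^2-a$ and $t$. The discs of the tube are then orbit cylinders near the boundary. So we can choose adapted structures $J_x$ for which these discs form a filling. We must show that it is $V_x$.

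This can be checked at each $x$ separately. By continuity we may deform $J_x$, provided the discs stay holomorphic. A thin tube misses some fiber $S=pt\times S^2$, and we arrange that $S$ is holomorphic as well. The spheres of Lemma \ref{break} are $J_x^k$--holomorphic for large $k$. So their limit cycle is a limit fiber, and it contains some $P_s$. If $P$ is a disc of the tube, then $P\cdot S=0$, and Lemma \ref{limit}(1) gives $P\cdot P_s=0$. The two fillings have the same class, so they coincide.
\end{proof}

\subsection{Deforming a filling to a tube}

\begin{proposition}\label{onto}
Every family of essential tori over a sphere $Y=S^j$ is homotopic to a family of boundaries of tubes.
\end{proposition}

\begin{proof}
We may assume that the family is smooth.

\paragraph{Closing up some of the leaves.}
Let $W$ be the set of pairs $(x,s)$ for which $m=1$ in Proposition \ref{fibers}(3). It is open, since affine leaves in class $\alpha$ persist in limits.

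For a generic family $J_x$, the set $W$ projects onto $Y$. To see this, cover $Y$ by finitely many closed balls, and over each ball choose $j+1$ distinct geodesics in class $\alpha$. Suppose that at some $x$ none of them gives a point of $W$. The corresponding curves $N_s$ have index $e+2-2m\le2-m\le0$. So we have a collection of distinct simple curves of nonpositive index, with $j+1$ ends prescribed. Such collections have expected dimension at most $j-(j+1)$ over $Y$. All these curves pass through the region where $J_x$ may be perturbed, so generically there are none.

For $(x,s)\in W$ the curve $N_s$ is a leaf, and it depends continuously on $(x,s)$. Choose a compact set $W_0\subset W$ whose interior still projects onto $Y$. Straighten the fillings $V_x$, and straighten the leaves $N_s$ over a neighborhood of $W_0$. Then $P_s$ and $N_s$ are the two halves of the cylinder $\{s=\text{const},\,t=0\}$ near $L_x$. They join to form an embedded symplectic sphere $S_s$ in the fiber class. These spheres are mutually disjoint, and $S_s$ meets $V_x$ exactly in the closed disc $P_s$.

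Choose tame structures $I_x$ on $X$, standard near $Z\cup\partial X$, which make $S_s$ holomorphic for $(x,s)\in W_0$. Let
\[ \pi_x\colon X\to Z=\Sigma \]
be the resulting fibration. If $(x,s)$ is interior to $W_0$, then over a small neighborhood of $\pi_x(S_s)$ the solid torus $V_x$ is a union of discs in fibers, lying over an arc parametrized by $s$.

\paragraph{A circle action.}
The characteristics of $\omega|_{V_x}$ define a symplectic connection on the disc bundle $V_x\to S^1$. Near the boundary, parallel transport commutes with the given circle action. Extend that action to area preserving circle actions $R_s$ on the discs. This is a contractible choice, since the symplectomorphisms of a disc which are the identity near its boundary form a contractible group, as do those among them that commute with rotation.

Choose a smooth probability density $\nu_x$ on the circle of geodesics, supported in the interior of $W_0$ and continuous in $x$. Let $g_x$ be the function of mean zero with $g_x'=\nu_x-1$. Define a new action on the disc over $s$ by parallel transport of $R_{s+g_x(s)}$ along the interval from $s+g_x(s)$ to $s$. It agrees with the old action near the boundary.

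The map $s\mapsto s+g_x(s)$ is locally constant outside the support of $\nu_x$. There the new action is parallel, so it preserves $\omega|_{V_x}$. Average $\omega|_{V_x}$ over the new action. The result has the form
\[ \omega|_{V_x}+dH_x\wedge ds, \]
where $H_x$ vanishes near $L_x$ and outside the discs over the support of $\nu_x$.

\paragraph{Inflation.}
Use a partition of unity to write $H_x$ as a sum of functions $H_i$, each supported over a small arc as above. Extend $s$ from this arc to a function $s_i$ on a neighborhood in $\Sigma$. Extend $H_i$ to $X$, with support over that neighborhood and away from $L_x\cup Z$. The exact form
\[ \eta_x=\sum_i dH_i\wedge\pi_x^*ds_i \]
vanishes on the fibers of $\pi_x$ and restricts to $dH_x\wedge ds$ on $V_x$. Choose a nonnegative 2--form $\sigma_x$ on $\Sigma$, supported in these neighborhoods and positive on $\pi_x(\operatorname{supp}\eta_x)$. Then $\pi_x^*\sigma_x$ vanishes on $V_x$. As in Thurston's construction \cite{Th},
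\[ (\omega+\lambda\eta_x+K\pi_x^*\sigma_x)^2=(\omega+\lambda\eta_x)^2+2K\,\omega\wedge\pi_x^*\sigma_x . \]
So we obtain a path of symplectic forms by first increasing $K$ from $0$ to a large constant, and then increasing $\lambda$ from $0$ to $1$. The torus $L_x$ is Lagrangian throughout. At the end of the path $V_x$ is a tube.

\paragraph{Returning to $M$.}
Each form on this path is joined to a product form as follows. First decrease $\lambda$ to $0$. Then deform $I_x$, and with it $\pi_x$, to the product structure. This second path depends continuously on all parameters, and it is constant when $K=\lambda=0$. Its forms are symplectic and have a fixed restriction to $Z$. They agree near $\partial X$ and are cohomologous relative to it.

Moser's lemma now identifies each form on the first path with a product form, by a diffeomorphism preserving $Z$. This product form differs from $\omega$ only in the area form on $\Sigma$. After applying Moser's lemma on $\Sigma$ and rescaling $\C$, we obtain conformally symplectic embeddings of $\operatorname{int}X\setminus Z$ into $M$, which start at the inclusion. The images of $L_x$ give the required homotopy.
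\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{onto} and Lemma \ref{shrink}, every sphere of essential tori is freely homotopic to $\tau$ of a sphere of knots. By Lemma \ref{left}, $\kappa$ is a left inverse to $\tau$. So $\tau$ is bijective on components and injective on homotopy groups. A sphere killed by $\kappa$ is freely homotopic to $\tau$ of a null-homotopic sphere, and is therefore trivial. Thus $\kappa$ is injective on homotopy groups too, and both maps are isomorphisms.
\end{proof}

\section{Tori in $\R^4$: proof of Theorem \ref{B}}

Now $X=\C P^2$. Affine curves of nonpositive Maslov index can occur, and fillings can degenerate as $J$ varies. We show that some filling always exists, and then study what happens when there are two.

\subsection{Existence of fillings}

Call an affine leaf \emph{neutral} if it has intersection number zero with every affine curve. For fixed $J$, this property is constant on components of the space of leaves.

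\begin{proposition}\label{neutral}
For every Lagrangian torus $L\subset\R^4$ and every adapted $J$, there is a filling by neutral leaves.
\end{proposition}

\begin{proof}
We begin with a general observation. Suppose that curves $A_j$ have intersection number zero with every affine curve, and that their limit cycle $F$ has an affine component $P$ with $c(P)\ge1$. Then $P$ is a neutral leaf. Indeed, Lemma \ref{limit}(1) gives $0\ge P\cdot F$, while $P\cdot P\ge0$. So $P$ has intersection number zero with every component of $F$, and it is a leaf by \eqref{key}. If $A$ is any other affine curve, then $0\ge A\cdot F\ge A\cdot P\geq0$.

Apply Lemma \ref{break} to the line $Z$. The resulting lines have intersection number zero with every affine curve. Their limit cycle has one component $N$ meeting $Z$, and $N$ has ends. Lemma \ref{limit}(1) and Proposition \ref{int} give
\[ 1\ge N\cdot N\ge c(N)+n(N)-2. \]
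So $c(N)\le2$. The total is $3$, so some affine component has $c\ge1$. Hence neutral leaves exist.

By compactness, only finitely many areas of leaves occur below any bound. Take a neutral leaf of least area, and a sequence in its component. The limit cycle is affine with total $c$ equal to $1$. By the observation it contains a neutral leaf, which must carry all the area. So this leaf is the whole cycle, and the lower levels are trivial cylinders. The component is therefore compact.
\end{proof}

\subsection{Two fillings bound a ball}

\begin{proposition}\label{pair}
The classes of two disjoint fillings form a basis of $H_1(L)$. In particular, there are never three mutually disjoint fillings. Given a family of tori with an unordered pair of disjoint fillings, one can choose continuously, for each filling, a smoothly embedded disc in $\R^4$ and an isotopy from the core to the boundary of this disc.
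\end{proposition}

\begin{proof}
Straighten the fillings to ruled solid tori $V,V'$ with $V\cap V'=L$. Their classes $\alpha,\beta$ are distinct and have Maslov index 2, so they are linearly independent. Thus $V\cup V'$ is a lens space in $\R^4$, whose first homology is cyclic of order $|\det(\alpha,\beta)|$. By Alexander duality and the Mayer--Vietoris sequence this group has the form $G\oplus G$. So it is trivial, and $\alpha,\beta$ is a basis. Three classes of Maslov index 2 cannot be pairwise bases, since they lie on an affine line.

Let $(\varphi,\psi)\in(\R/\Z)^2$ be flat coordinates on $L$ in which $\alpha$ and $\beta$ are the coordinate circles. Let $(\xi,\zeta)$ be the conjugate momenta, normalized so that $L=\{(\xi,\zeta)=(a,b)\}$, where $a,b$ are the areas of the discs. Near $L$, the solid tori $V$ and $V'$ lie over the rays from $(a,b)$ with directions
\[ -\bigl(|\alpha|^2,\langle\alpha,\beta\rangle\bigr)\qquad\text{and}\qquad-\bigl(\langle\alpha,\beta\rangle,|\beta|^2\bigr). \]
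The Gram determinant is positive. So the sector of angle less than $\pi$ between these rays lies on the side of decreasing $\zeta$ of the first ray, and on the side of decreasing $\xi$ of the second. Let $B$ be the closure of the component of $\R^4\setminus(V\cup V')$ which contains this sector.

We complete $B$ abstractly. Identify $V$ with $\{\pi|z_1|^2\le a\}\times S^1_\psi$, preserving area on each disc, so that $(\pi|z_1|^2,\arg z_1)=(\xi,2\pi\varphi)$ near the boundary. This is a contractible choice. Then
\[ \omega|_V=\omega_\C+dh\wedge d\psi \]
for a function $h$ which equals $\zeta$ near the boundary. Attach to $B$ along $V$ the region
\[ \{(z_1,\psi,\zeta):\ \pi|z_1|^2\le a,\ \zeta\ge h\},\qquad\text{with form }\ \omega_\C+d\zeta\wedge d\psi . \]
Attach the analogous region along $V'$. Between these two regions insert $\{\xi\ge a,\ \zeta\ge b\}\times T^2$. Near $L$ the three pieces fill exactly the complement of the sector. So we obtain a symplectic manifold $\widehat B$ without boundary, which is smoothly the union of $B$ with an infinite collar. Setting $(\pi|z_2|^2,\arg z_2)=(\zeta,2\pi\psi)$ identifies the new end with the complement of a large polydisc in $\C^2$.

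If $B$ were unbounded, $\widehat B$ would have two standard ends. Compactifying both would give a closed symplectic 4--manifold with two disjoint symplectic spheres of square one. This is impossible, since one such sphere forces $b^+=1$ \cite{Mc}. So $B$ is compact, and $H_2(B)=0$.

By the theorem of Gromov and McDuff \cite{Gr,Mc}, there is a symplectomorphism $\widehat B\to\C^2$ which agrees with our identification outside a compact set, and these symplectomorphisms form a contractible space. The coordinates $(\varphi,\psi)$ are defined up to translation and exchange. These changes act on $\C^2$ by unitary maps preserving the pair of axes. So in a family we may choose the symplectomorphisms continuously, with values in the associated bundle of copies of $\C^2$.

Increasing $\zeta$ carries the core $\{z_1=0\}$ of $V$ to a large round circle in the $z_2$--axis, which bounds a round disc in $\widehat B\cong\C^2$. Now compress the collar, so that $\widehat B$ is isotoped smoothly into $B$ while $B$ stays inside itself. This carries the disc and the isotopy into $B\subset\R^4$. The same construction applies to $V'$.
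\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\mathcal D$ be the space of smoothly embedded discs in $\R^4$. It is homotopy equivalent to the Grassmannian of 2--planes, a manifold of dimension 4. Let $\mathcal C$ be the mapping cone of the boundary map $\mathcal D\to\K$. Then $H_n(\K)\to H_n(\mathcal C)$ is injective for $n\ge5$.

It therefore suffices to prove the following. Let $Y_0\subset Y$ be finite polyhedra, and let $K_x$ be a family of knots over $Y_0$. If $\tau(K_x)$ extends to a family of Lagrangian tori over $Y$, then $K_x$ extends to a map $Y\to\mathcal C$.

As in Lemma \ref{left}, choose adapted structures over $Y_0$ for which the standard tubes are fillings. Extend these structures over $Y$. The tubes continue to fillings $V_0$ over an open neighborhood $O$ of $Y_0$. Fix a smaller closed neighborhood $U_0\subset O$, and a path metric on $Y$.

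For each $x\in Y$, choose a neutral filling by Proposition \ref{neutral}. Choose $r_x>0$ so that this filling continues over the ball of radius $4r_x$ about $x$, and so that $2r_x$ is less than the distance from $U_0$ to $Y\setminus O$. Finitely many open balls of radius $r_x$ cover $Y$. Denote their closures by $U_i$, their centers by $x_i$, and the continued fillings by $V_i$.

I claim that wherever two of the sets $U_0,U_1,\dots$ meet, the corresponding fillings are equal or disjoint. If $U_i$ meets $U_j$, and either $j=0$ or $U_j$ is the larger ball, then $V_j$ is defined over all of $U_i$. At $x_i$ the filling $V_i$ is neutral, so the intersection number of their leaves is zero. It remains zero over the connected set $U_i$, which proves the claim.

By Proposition \ref{pair}, at most two distinct fillings occur among the $V_i$ at each point. Where two occur, both cores come with discs and isotopies. Choose a partition of unity subordinate to the interiors of the $U_i$, whose member for $U_0$ equals $1$ on $Y_0$. Give each filling the total weight $w$ of the indices which represent it.

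Define the extension using the filling of weight $w\ge\frac12$. If $w=1$, take its core. As $w$ decreases to $\frac34$, follow the isotopy to the boundary of its disc. As $w$ decreases further to $\frac12$, move along the cone line of that disc to the cone point. This is a continuous map $Y\to\mathcal C$ which extends $K_x$.

Finally, a generator of the kernel of the Maslov class forms a basis together with the class of any filling, so it orients the core. The same proof, with oriented discs, gives the statement for $\K^+$ and $\Lag^+$.
\end{proof}

\end{document}
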